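\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Teich{Teich}
\DeclareMathOperator\Mod{Mod}
\DeclareMathOperator\md{mod}
\DeclareMathOperator\Dir{Dir}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\newcommand\M{{\mathcal M}}
\newcommand\CC{{\mathcal C}}
\newcommand\Z{{\bf Z}}
\newcommand\head[1]{\medskip\noindent{\bf #1 }}

\title{Minimizing geodesics in moduli space:\\
exact reduction theory and the horofunction compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with $n$ punctures, where $3g-3+n\geq 1$, and give the moduli space $\M(S)$ the Teichm\"uller metric. This paper is about the geodesics that realize distance in $\M(S)$. We prove that all of them, whether segments, rays or lines, have combinatorial complexity bounded in terms of $S$ alone. From this we compute the distance to a far away point up to an exponentially small error, find the exact amount by which each ray fails to minimize, and identify the horofunction compactification of $\M(S)$.

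Our starting point is a theorem of Farb and Masur \cite[Theorem 1.4]{FM1}. A Teichm\"uller ray is eventually distance minimizing (EDM) in $\M(S)$ exactly when it is {\em Strebel}, meaning that its vertical cylinders fill the surface. It is distance minimizing up to an additive constant (ADM) exactly when it has at least one vertical cylinder. This describes the tail of a ray, from a time that depends on the ray, and places no restriction on finite segments.

\head{Minimizing geodesics.}
Fix a finite index subgroup $\Gamma$ of the mapping class group $\Mod(S)$. Let $d$ be the Teichm\"uller metric on $\Teich(S)$, and let $d_\Gamma$ be the induced metric on $\M_\Gamma=\Teich(S)/\Gamma$. A geodesic in $\Teich(S)$ is {\em $\Gamma$-minimizing} if it projects isometrically to $\M_\Gamma$.

\begin{definition}[{\bf Siegel sets}]
Let $P$ be a pants decomposition, with Fenchel-Nielsen coordinates $(\ell_\alpha,\theta_\alpha)_{\alpha\in P}$ scaled so that a Dehn twist changes $\theta_\alpha$ by $1$. Put
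$$\Omega(P,L)=\{X\in\Teich(S):\ \ell_\alpha(X)<L,\ |\theta_\alpha(X)|<L\mbox{ for all }\alpha\in P\}.$$
A {\em Siegel set} is a finite union of sets of this form.
\end{definition}

By Bers' theorem, there is a Siegel set whose $\Gamma$-translates cover $\Teich(S)$. Our main result is the following.

\begin{theorem}[{\bf Minimizing geodesics have bounded complexity}]
\label{thm:main}
For each Siegel set $\Omega$ there is a finite set $\Phi\subset\Mod(S)$ with the following property. If $X\in\Omega$, $Y\in\phi\Omega$, and the segment $[X,Y]$ is $\Gamma$-minimizing, then $\phi\in\Phi$.
\end{theorem}

Both endpoints may lie arbitrarily deep in the cusp, and the segment may have any length. For the next statement, recall that the {\em Dirichlet domain} $\Dir(X)$ is the intersection of the half-spaces $\{Y:d(X,Y)\leq d(\phi X,Y)\}$, $\phi\in\Gamma$.

\begin{corollary}[{\bf Exact reduction theory}]
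\label{cor:main}
\
\begin{enumerate}
\item For each Siegel set $\Omega$ there is a finite set $\Phi\subset\Gamma$ such that $d_\Gamma(X,Y)=\min_{\phi\in\Phi}d(\phi X,Y)$ for all $X,Y\in\Omega$.
\item A single Siegel set contains a lift of every minimizing segment, ray and line in $\M_\Gamma$. Minimizing rays are Strebel. Minimizing lines are Strebel in both directions, and their pairs of core multicurves fall into finitely many $\Gamma$-orbits.
\item There is $N=N(S,\Gamma)$ such that any two points of $\M_\Gamma$ are joined by at most $N$ minimizing geodesics, and every Dirichlet domain is the intersection of at most $N$ of its half-spaces.
\end{enumerate}
\end{corollary}

The closest earlier result on distances is the model of $\M(S)$ in \cite{FM2}, which gives them up to an additive constant; see also Leuzinger \cite{Le}. An estimate of that kind cannot locate the minimizing homotopy class, since unboundedly many classes can come within $\epsilon$ of the minimum. The case $X=Y$ of Theorem \ref{thm:main} is the classical finiteness property of rough fundamental domains; see Keen \cite{Kee}. Dirichlet domains in $\Teich(S)$ were studied by McCarthy and Papadopoulos \cite{MP}, and we know of no earlier proof that they are finite-sided. A uniform bound on the number of minimizing geodesics is asserted in \cite[\S4.1]{FM1} and used there to reconstruct the Deligne-Mumford compactification. The reason given, a bound on the orders of stabilizers, accounts only for geodesics that differ by a stabilizer. Part (3) supplies the bound in general.

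We borrow the basic device of \cite[\S3.2]{FM1}. When a combinatorial type of Delaunay triangulation recurs, one builds a piecewise affine map that competes with the Teichm\"uller map. In \cite{FM1} one end of the geodesic is fixed and the other tends to infinity. To obtain uniform bounds we use the square Delaunay triangulations of Gu\'eritaud \cite{Gu}, which give Agol's veering triangulations \cite{Ag}, and we induct on the number of edges that are allowed to flip. This isolates a subsurface on which the geometry is controlled, however degenerate the rest of the surface may be. Frankel \cite{Fr} has also used these triangulations to estimate Teichm\"uller distance.

\head{The defect of a ray.}
Let $\mu=\sum\mu(\gamma)\gamma$ be a weighted multicurve. Define $\Lambda_X(\mu)$ to be the supremum of those $\lambda$ for which there is $\phi\in\Gamma$ such that $X$ contains disjoint annuli of moduli $\lambda\mu(\gamma)$ about the curves $\phi\gamma$. Set $\Lambda_X(0)=\infty$. To a surface $Y$ and to a quadratic differential $q$ we attach the weighted multicurves
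$$\mu_Y=\sum_{\ell_\gamma(Y)<\pi/2}\Big(\frac{\pi}{\ell_\gamma(Y)}-2\Big)\gamma,
\qquad \mu_q=\sum_C\md(C)\,\gamma_C .$$
Here $\ell_\gamma$ is hyperbolic length, and $C$ runs over the vertical cylinders of $q$, with core curves $\gamma_C$.

\begin{theorem}[{\bf Distance formula}]
\label{thm:defect}
\
\begin{enumerate}
\item For each compact $K\subset\M_\Gamma$ there is a constant $A$ such that
$$0\leq e^{2d_\Gamma(X,Y)}-\frac{1}{\Lambda_X(\mu_Y)}\leq A\qquad\mbox{for all }X\in K,\ Y\in\M_\Gamma .$$
\item If $r$ is the Teichm\"uller ray defined by $q$, then for every $X$
$$\lim_{t\to\infty}\big(t-d_\Gamma(X,r(t))\big)=\frac12\log\Lambda_X(\mu_q).$$
In particular $r$ is $\Gamma$-minimizing from time $0$ if and only if $\Lambda_{r(0)}(\mu_q)=1$.
\end{enumerate}
\end{theorem}

The ADM half of the Farb-Masur theorem says when the limit in (2) is finite. We recover the EDM half in \S\ref{sec:rays}. For a fixed ray in $\Teich(S)$, formulas of this type are due to Kerckhoff \cite{Ke} and Walsh \cite{Wa}; see \cite{Am,HLMQ} for pairs of rays. What has to be added in $\M_\Gamma$ is control of the minimum over infinitely many markings.

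\head{The horofunction compactification.}
The horofunction compactification of $\M_\Gamma$ is the closure of the set of functions $d_\Gamma(\cdot,Y)-d_\Gamma(X_0,Y)$ under locally uniform convergence. Ji and MacPherson \cite{JM} determined it for locally symmetric spaces, and \cite[\S5.1]{FM1} shows that a hypothesis of their method fails for $\M(S)$. We regard points of the curve complex $\CC(S)$ as projective classes of weighted multicurves.

\begin{theorem}[{\bf The horofunction boundary}]
\label{thm:horo}
The map
$$[\mu]\mapsto h_\mu,\qquad h_\mu(X)=\frac12\log\frac{\Lambda_{X_0}(\mu)}{\Lambda_X(\mu)},$$
is a homeomorphism from $\CC(S)/\Gamma$ onto the horofunction boundary of $\M_\Gamma$. A sequence $Y_j$ leaving every compact set converges to $h_\mu$ if and only if $[\mu_{Y_j}]\to[\mu]$. Every point of $\M_\Gamma$ is joined to every boundary point by a minimizing Strebel ray.
\end{theorem}

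Thus the Teichm\"uller metric produces the tropical compactification of $\M(S)$ considered by Lang \cite{La} and Odaka \cite{Od}. The situation in $\Teich(S)$ is quite different. There the horofunction boundary is the Gardiner-Masur boundary \cite{LS,Wa}, and in complex dimension at least two the limits of rays are nowhere dense in it \cite{AF}.

\section{Collars, extremal length and triangulations}

We write $a\lesssim b$ if $a/b$ is bounded above, and $a\asymp b$ if also $b\lesssim a$. Unless we say otherwise, bounds depend only on $S$, $\Gamma$ and the Siegel set under discussion.

\subsection{Teichm\"uller geodesics}

Two points of $\Teich(S)$ lie on a unique geodesic, and geodesics extend uniquely. A geodesic $r$ is given by a unit area quadratic differential $q$ on $r(0)$. The flat structure $q_t$ on $r(t)$ is obtained by multiplying horizontal lengths by $e^t$ and vertical lengths by $e^{-t}$. We keep the underlying surface fixed, so that the identity is the Teichm\"uller map.

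Let $\Sigma$ be the set of zeros and punctures. A {\em cylinder} is a maximal annulus swept out by parallel closed geodesics that miss $\Sigma$, in any direction. Each of its boundary circles meets $\Sigma$. By Gauss-Bonnet, a curve is the core of at most one cylinder.

\begin{lemma}[{\cite[\S3.2]{FM1}}]
\label{lem:fake}
Suppose $r$ is $\Gamma$-minimizing on $[t,t+s]$. Then no quasiconformal map $r(t)\to r(t+s)$ with mapping class in $\Gamma$ has dilatation at most $e^{2s}$ almost everywhere and less than $e^{2s}$ on an open set.
\end{lemma}

\begin{proof}
The unique extremal map in the homotopy class has constant dilatation. That dilatation would therefore be less than $e^{2s}$.
\end{proof}

\subsection{Collars and extremal length}

The annular cover of a closed geodesic $\alpha$ of length $\ell$ is $\{0<y<\pi/\ell\}/\Z$, with coordinate $z=x+iy$. Vertical segments in this coordinate are called {\em radial}. By the collar lemma the parts $\{1/2\leq y\leq\pi/\ell-1/2\}$ embed, disjointly for disjoint simple curves, and simple geodesics shorter than $\pi/2$ are disjoint. If $\ell<\pi/2$ we call $\{1\leq y\leq\pi/\ell-1\}$ the {\em collar} of $\alpha$. Its modulus is $\mu_X(\alpha)$. Every annulus about $\alpha$ has modulus at most $\pi/\ell$.

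For $X\in\Omega(P,L)$, let $X_P$ be what remains after deleting the open collars of the curves of $P$ and the cusp neighborhoods bounded by horocycles of length $1$. The injectivity radius is bounded below on $X_P$. Fix $X_0\in\Teich(S)$ and write $\|\beta\|=\Ext_{X_0}(\beta)^{1/2}$, where $\Ext$ is extremal length.

\begin{lemma}
\label{lem:normal}
Let $X\in\Omega(P,L)$, and choose a radial arc across the collar of each $\alpha\in P$ that has one. Every simple closed curve $\beta$ is homotopic to a loop consisting of $i(\beta,\alpha)$ copies of each chosen arc, together with arcs in $X_P$ of total length $\lesssim\|\beta\|$.
\end{lemma}

\begin{proof}
The Dehn-Thurston coordinates of $\beta$ are $\lesssim\|\beta\|$, and the twist coordinates of $X$ are bounded. So $\beta$ is homotopic to a loop made of $\sum i(\beta,\alpha)\lesssim\|\beta\|$ simple orthogeodesics in the pairs of pants, joined by arcs that wind a total of $\lesssim\|\beta\|$ times about the curves of $P$. The orthogeodesics are radial in the collars. They have bounded length in $X_P$, because truncated pants with boundary lengths in $[0,L]$ form a compact family. Now slide the winding to the ends of the collars, where the circumference is bounded.
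\end{proof}

If $X$ contains disjoint annuli of moduli $M_j$ about curves $\gamma_j$, then for every measured foliation $F$
\begin{equation}
\label{eq:lower}
\Ext_X(F)\geq\sum_j M_j\,i(F,\gamma_j)^2 .
\end{equation}
For curves, use the metric that is flat of circumference $i(F,\gamma_j)$ on the $j$th annulus and zero elsewhere. The general case follows by continuity. We need a converse with only an additive error.

\begin{lemma}
\label{lem:ext}
For $X\in\Omega(P,L)$ and every measured foliation $F$,
$$0\leq\Ext_X(F)-\sum_{\alpha\in P}\mu_X(\alpha)\,i(F,\alpha)^2\lesssim\Ext_{X_0}(F).$$
\end{lemma}

\begin{proof}
It suffices to prove the upper bound for a simple closed curve $\beta$. Let $q$ be the unit area one-cylinder differential with core $\beta$, so that $\Ext_X(\beta)=\ell_q(\beta)^2$. Let $A_\alpha$ be the $q$-area of the part $\{2\leq y\leq\pi/\ell-2\}$ of the collar of $\alpha$, and let $A_0=1-\sum A_\alpha$.

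By the mean value inequality, the $q$-metric on $X_P$ is $\lesssim\sqrt{A_0}$ times the hyperbolic metric. By averaging and Cauchy-Schwarz, some radial arc across the collar of $\alpha$ has $q$-length at most $\sqrt{\mu_X(\alpha)A_\alpha}+\sqrt{2A_0}$. Lemma \ref{lem:normal} now gives
$$\ell_q(\beta)\leq\sum_\alpha i(\beta,\alpha)\sqrt{\mu_X(\alpha)A_\alpha}+O(\|\beta\|)\sqrt{A_0}.$$
Apply Cauchy-Schwarz once more.
\end{proof}

\subsection{Square Delaunay triangulations}

Call $q$ {\em generic} if it has no horizontal or vertical saddle connection. An {\em empty square} is an isometrically immersed square, with horizontal and vertical sides, whose interior misses $\Sigma$. If at least three points of its boundary map to $\Sigma$, their convex hull is a {\em cell}.

We use the following from \cite[Proposition 2.1 and Remark 2.2]{Gu}, where the proof needs only that $q$ is generic. The cells of $q_t$ decompose the surface, with vertex set $\Sigma$. They form a triangulation $\Delta_t$, except at a discrete set of times when some cells are quadrilaterals with one vertex on each side of their square. At such a time the triangulation undergoes a {\em flip}: the diagonal joining the two vertical sides is replaced by the diagonal joining the two horizontal sides. We perform simultaneous flips one at a time, in any order.

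Let $n_0=n_0(S)$ bound the number of edges and the number of triangles. The {\em width} and {\em height} of an edge are the absolute values of its horizontal and vertical components. Two properties are immediate.

\begin{itemize}
\item[(D1)] In a flip, the old diagonal is the widest of the six edges involved, and its width is the sum of the widths of two sides of the quadrilateral. The same holds for the new diagonal with heights in place of widths. At the time of the flip, the old width equals the new height.
\item[(D2)] In a triangle, the largest width is the sum of the other two, and likewise for heights. No side is both widest and tallest, and slopes of both signs occur. Otherwise one vertex would lie inside the rectangle spanned by the other two, and so inside the square.
\end{itemize}

The {\em central curve} of a cylinder is the closed geodesic halfway across it.

\begin{lemma}
\label{lem:strip}
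Let $C$ be a cylinder of modulus at least $2$, with distance $H$ across it and central curve $c$. Suppose a cell meets $c$. Then it meets $c$ in a single segment, it meets the central curve of no other cylinder of modulus at least $2$, and its diameter is less than $3H$. If it is a quadrilateral, both diagonals cross $c$.
\end{lemma}

\begin{proof}
Let $l\leq H/2$ be the circumference of $C$, and let $Q$ be the square of the cell, of side $s$. Develop $Q$ in the plane, together with the strip covering $C$ whose middle line meets the cell. The cell has vertices on both sides of the strip, so $s\geq H/\sqrt2>l$.

Each boundary line of the strip carries points of $\Sigma$ with gaps at most $l$, so it meets $Q$ in a chord of length at most $l$. Such a chord cuts off a corner. Hence the part of $Q$ outside the strip consists of two corners of diameter at most $l$. It follows that $s\leq H+2l$, which bounds the diameter. The diagonals of a quadrilateral have length at least $s>l$, so they cross the strip.

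Two cylinders of modulus at least $2$ cannot cross, since the circumference of each would be at least the distance across the other. So a second strip, with data $l',H'$, would have to cross $Q$ within one of the two corners. This gives $H'\leq l$ and, by symmetry, $H\leq l'$, which is impossible.
\end{proof}

The triangles meeting $c$ therefore form an annulus $N(C)$, possibly with identifications on its boundary. These annuli have disjoint interiors, so there are at most $n_0$ of them. An edge that enters $C$ must cross it, so $C\subset N(C)$. As long as $\md(C)\geq2$, no boundary edge of $N(C)$ is flipped.

Let a straight segment cross $C$ with holonomy $u$, and let $v$ be the holonomy of the core, oriented so that $\zeta=u/v$ has $\im\zeta=\md(C)$. The {\em twisting} of the segment is $\re\zeta$. Let $T_C$ be the Dehn twist that increases twisting by $1$. The edges that cross $C$ are disjoint, so there is an integer $n_C$ within $1$ of the twisting of each of them. Lemma \ref{lem:strip} gives
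\begin{equation}
\label{eq:twist}
|n_C|\leq3\md(C)+1 .
\end{equation}

\section{Flips along a minimizing geodesic}
\label{sec:flips}

In this section $\Gamma$ is normal of index $\kappa$, and $r:[0,T]\to\Teich(S)$ is $\Gamma$-minimizing with $q$ generic. Put $M_0=2+\kappa/2$, and call a cylinder {\em long} if its modulus is at least $M_0$.

\begin{definition}[{\bf Crossing number}]
Let $q$ be generic, with triangulation $\Delta$, and let $\tau=\prod T_C^{n_C}$, the product being over the long cylinders. For a simple closed curve $\beta$, let $L_q(\beta)$ be the least number of crossings with $\Delta$ of a loop that misses $\Sigma$ and is homotopic in $S$ to $\tau\beta$.
\end{definition}

Straightening two such loops in each triangle shows that
\begin{equation}
\label{eq:int}
i(\beta,\beta')\leq L_q(\beta)L_q(\beta').
\end{equation}
A flip, or a bounded change in some $n_C$, changes $L_q$ by a bounded factor. So the choices in the definition do not matter. The aim of this section is the following.

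\begin{proposition}
\label{prop:cross}
$L_{q_0}(\beta)\asymp L_{q_T}(\beta)$, uniformly in $r$ and $\beta$.
\end{proposition}

\subsection{Cylinders twist very little}

\begin{lemma}
\label{lem:cyl}
The twisting of a segment across a cylinder varies by at most $\kappa/2$ on $[0,T]$. Moreover, $[0,T]$ is a union of boundedly many intervals $J$ such that each cylinder has modulus either at least $M_0$ throughout $J$ or at most $M_0$ throughout $J$.
\end{lemma}

\begin{proof}
The parameter $\zeta(t)$ traces a unit speed geodesic in the upper half-plane, viewed as the Teichm\"uller space of the torus. Suppose $|\re\zeta(t')-\re\zeta(t)|>\kappa/2$. Then one of the points $\zeta(t')\pm\kappa$ is strictly closer to $\zeta(t)$ than $\zeta(t')$ is. So the affine map of $C$ that agrees with the identity on $\partial C$ and represents $T_C^{\pm\kappa}\in\Gamma$ has dilatation less than $e^{2|t'-t|}$. Extending it by the identity contradicts Lemma \ref{lem:fake}.

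On an arc of a hyperbolic geodesic of horizontal extent at most $\kappa/2$, the maximum of $\im\zeta$ exceeds its larger endpoint value by at most $\kappa/2$. So a cylinder that is ever long has modulus at least $2$ at time $0$ or at time $T$. There are at most $2n_0$ such cylinders, and each has modulus exactly $M_0$ at most twice. Cut $[0,T]$ at these times.
\end{proof}

Fix such an interval $J$, and let $\CC_J$ be the set of cylinders that are long throughout $J$. The annuli $N(C)$, $C\in\CC_J$, do not change during $J$.

\subsection{Counting flips}

\begin{proposition}
\label{prop:flips}
Only boundedly many flips occur during $J$ outside the annuli $N(C)$, $C\in\CC_J$.
\end{proposition}

\begin{proof}
\head{Step 1 (The induction):}
Consider a run of consecutive flips during $J$. Choose a set of edges that survive the whole run, including the boundary edges of the $N(C)$. Call these edges {\em frozen} and the others {\em free}. Delete $\Sigma$ and cut along the frozen edges, and let $W$ be a component other than those in the $N(C)$. We show by induction on $j$ that if $W$ has at most $j$ free edges, then the run contains at most $B_j$ flips in $W$, for some $B_j=B_j(S,\Gamma)$. The proposition follows. We may take $B_0=0$.

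Let $W$ have $j$ free edges. Let $\Delta^0,\ldots,\Delta^N$ be its successive triangulations, and let $t_k$ be the time of the flip that produces $\Delta^k$. If a free edge survives part of the run, we may freeze it for that part, which cuts $W$ into at most two pieces with fewer free edges. So with $B=2B_{j-1}+1$:
\begin{equation}
\label{eq:life}
\mbox{no free edge survives $B$ consecutive flips in $W$.}
\end{equation}
For the rest of the proof, implied constants may depend on $B$ but not on $N$. We assume that $N$ is large and derive a contradiction.

\head{Step 2 (Free edges have comparable size):}
Measure widths $w(e)$ and heights $h(e)$ in $q_0$. Let $w_k$ and $h_k$ be the largest width and the largest height of an edge of $\Delta^k$, free or frozen. By (D1),
\begin{equation}
\label{eq:double}
w_{k+1}\leq w_k\leq2w_{k+1},\qquad h_k\leq h_{k+1}\leq2h_k .
\end{equation}
Put $D=Bn_0$. We claim that each free edge $e$ of $\Delta^k$ satisfies
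\begin{equation}
\label{eq:spread}
w(e)\geq w_{k+D}\ \mbox{ if }k\leq N-D,\qquad h(e)\geq h_{k-D}\ \mbox{ if }k\geq D .
\end{equation}

Call a triangle {\em narrow} if all its sides have width at most $w(e)$. By (D1), when an edge of width at most $w(e)$ is flipped, both old triangles and both new triangles are narrow. So the union of the narrow triangles never shrinks, and it is nonempty by the time $e$ is flipped. If it is not all of $W$, some free edge $e'$ lies between a narrow triangle and one that is not narrow. By (\ref{eq:life}), $e'$ is flipped within $B$ steps, and at that moment the triangles on both sides of it are narrow. Thus the number of narrow triangles increases every $B$ steps until all are narrow. This proves the first inequality. Reversing time gives the second.

Now let $N/3\leq k\leq2N/3$. By (\ref{eq:double}) and (\ref{eq:spread}), free edges have $w(e)\asymp w_k$ and $h(e)\asymp h_k$. The last sentence of (D1) then gives
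\begin{equation}
\label{eq:time}
e^{2t_k}\asymp h_k/w_k .
\end{equation}
So at time $t_k$ every free edge of $\Delta^k$ has both width and height $\asymp\rho_k:=\sqrt{w_kh_k}$.

\head{Step 3 (Frozen edges are short):}
If $B\leq k\leq N-B$, no triangle of $\Delta^k$ has two frozen sides. Indeed, its third side is created by one flip and removed by another, and the triangle does not change in between. By (D1) that side would be both widest and tallest, contrary to (D2).

Let $b$ be a frozen edge of $W$, and let $B\leq k\leq N-D$. In a triangle of $\Delta^k$ containing $b$, the other two sides have width at least $w_{k+D}\geq w(b)$. So (D2) gives $w_k\geq w_{k+D}+w(b)$. Iterating this, and doing the same for heights, we find for $N/3\leq k\leq 2N/3$ that $w(b)\lesssim w_k/N$ and $h(b)\lesssim h_k/N$. From now on $k$ stays in this range. Then
\begin{equation}
\label{eq:short}
b\mbox{ has length }\lesssim\rho_k/N\mbox{ at time }t_k .
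\end{equation}

The two free sides of a triangle containing $b$ are therefore nearly equal as vectors, and their slopes have the same sign. By (D2), the slope of $b$ has the other sign. The directions of free edges are bounded away from the axes, so {\em the angle between $b$ and either free side is bounded away from $0$ and $\pi$} at time $t_k$. For the same reason, a triangle with three free sides has area $\asymp\rho_k^2$ and angles bounded below.

The number of triangles and the number of frozen sides do not depend on $k$. So either every $\Delta^k$ has a triangle with three free sides, or in every $\Delta^k$ each triangle has exactly one frozen side.

\head{Step 4 (First case: a better map):}
Suppose there is a triangle with three free sides. Then $\rho_k^2\asymp{\rm Area}(W)$, which does not depend on $k$. Applying (D2) and (\ref{eq:spread}) to that triangle gives $w_k\geq2w_{k+D}$ and $h_k\geq2h_{k-D}$. By (\ref{eq:time}), $t_{k'}-t_k$ is large whenever $k'-k$ is large.

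There are boundedly many combinatorial types of triangulations of $W$ with labelled vertices and labelled frozen sides, and there are $\kappa$ cosets of $\Gamma$. So, given $s_0$, if $N$ is large enough we can find $k<k'$ with $s:=t_{k'}-t_k\geq s_0$ and a homeomorphism $G$ such that:
\begin{itemize}
\item $G$ fixes $\Sigma$, and is the identity on the frozen edges and outside $W$;
\item $G$ maps each triangle of $\Delta^k$ affinely onto a triangle of $\Delta^{k'}$;
\item the mapping class of $G$ lies in $\Gamma$.
\end{itemize}

View $G$ as a map $r(t_k)\to r(t_{k'})$. Outside $W$ its dilatation is $e^{2s}$. On a triangle with three free sides its dilatation is bounded, by Step 3. On a triangle with a frozen side $b$, it multiplies the length of $b$ by a factor between $e^{-s}$ and $e^s$, and the length of a free side by a factor $\asymp\rho_{k'}/\rho_k\asymp1$. These two sides make a definite angle in both the source and the target, so the dilatation is $\lesssim e^s$. For large $s_0$ the dilatation on $W$ is thus less than $e^{2s}$. This contradicts Lemma \ref{lem:fake}.

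\head{Step 5 (Second case: a long cylinder):}
Suppose each triangle has exactly one frozen side, so that the triangles form a cyclic chain. Develop the chain in the plane at time $t_k$, and orient the free edges $u_i$ from its left side to its right side. Consecutive $u_i$ differ by a frozen side. By (\ref{eq:short}) they all lie in one quadrant, so the holonomy of the chain is a translation, by a vector $v$.

The frozen sides, oriented along the chain, have slopes of the opposite sign and all cross the direction of the $u_i$ in the same sense. So they too lie in one quadrant. The vector $v$ is the sum of those on either side of one period of the chain. Hence $0<|v|\lesssim\rho_k/N$, and $v$ makes a definite angle with $u_0$.

The two sides of the chain therefore lie within $O(\rho_k/N)$ of two lines parallel to $v$, at distance $\asymp\rho_k$ from each other. The parallel lines that run between the two sides cross each $u_i$ once, and project to disjoint simple closed geodesics in $W$. They sweep out part of a cylinder $C$ of modulus $\gtrsim N$. For large $N$ this exceeds $M_0$, so $C\in\CC_J$. But then $C\subset N(C)$, which is disjoint from $W$. This contradiction completes the induction.
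\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cross}]
By Lemma \ref{lem:cyl} it is enough to compare the endpoints of one interval $J=[a,b]$. A cylinder outside $\CC_J$ that is long at $a$ or $b$ has modulus exactly $M_0$ there, and by (\ref{eq:twist}) we may omit it from $\tau$. Write $\tau_a,\tau_b$ for the resulting products. We show that $\tau_a^{-1}\Delta_a$ and $\tau_b^{-1}\Delta_b$ have bounded intersection number, which suffices.

Outside the annuli $N(C)$ this is Proposition \ref{prop:flips}. Inside $N(C)$, support the twists in $C$. By the choice of $n_C$ and Lemma \ref{lem:cyl}, the edges of both triangulations cross $C$ with bounded twisting, measured at time $a$. So they meet boundedly often in $C$. Each boundary circle of $C$ passes through a vertex on $\partial N(C)$, so the rest of $N(C)$ is a union of flat disks. In each disk two edges meet at most once.
\end{proof}

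\section{Flat geometry on a Siegel set}

We now compare crossing numbers with hyperbolic geometry.

\begin{proposition}
\label{prop:siegel}
For each Siegel set $\Omega$ and each simple closed curve $\beta$, the number $L_q(\beta)$ is bounded over all $X\in\Omega$ and all generic $q$ on $X$.
\end{proposition}

\subsection{Disks}

The first lemma uses the rescaling argument of Zalcman \cite{Za}.

\begin{lemma}
\label{lem:log}
Let $\{|z|<1\}$ be a conformal disk embedded in $X\setminus\Sigma$, on which $q=f(z)dz^2$. Then $|f'(0)/f(0)|$ is bounded in terms of $S$.
\end{lemma}

\begin{proof}
A ball of radius $R$ in the flat metric has area $\lesssim R^2$, since it is covered by the straight segments of length $R$ issuing from its center and from $\Sigma$.

Suppose the lemma fails along a sequence $f_j$. Let $z_j$ maximize $(\frac12-|z|)|f_j'/f_j|$ on $|z|\leq\frac12$, and put $\epsilon_j=|f_j(z_j)/f_j'(z_j)|$. The functions $f_j(z_j+\epsilon_j\xi)/f_j(z_j)$ have logarithmic derivative of modulus $1$ at $0$, and of modulus at most $1+o(1)$ on compact sets. By Liouville's theorem, a subsequence converges to $e^{a\xi}$ with $|a|=1$. In the metric $|e^{a\xi}||d\xi|^2$ the half-plane $\re(a\xi)<0$ lies within distance $5$ of $0$ and has infinite area. This contradicts the area bound, which is invariant under scaling.
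\end{proof}

Let $q$ be generic, with triangulation $\Delta$. The {\em weight} of an arc in $X\setminus\Sigma$ is the number of lifted edges met by a lift of the arc to the universal cover of $X\setminus\Sigma$. Weight is subadditive. An arc of weight $w$ is homotopic, relative to its endpoints, to one that crosses $\Delta$ at most $w$ times.

\begin{lemma}
\label{lem:small}
There is $\delta=\delta(S)>0$ such that, for any disk as in Lemma \ref{lem:log}, arcs in $\{|z|<\delta\}$ have bounded weight.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:log}, $f/f(0)$ is close to $1$ on a disk of definite radius. So for small $\delta$ there is an embedded round flat disk $V\subset X\setminus\Sigma$, of some radius $R$, such that $\{|z|<\delta\}$ lies in the concentric disk $V'$ of radius $R/2$. An edge $e$ meets $V$ in parallel chords. It suffices to show that two chords which meet $V'$, and which $e$ traverses in the same direction, are at least $R/20$ apart.

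The edge $e=[p,p']$ is a chord of an empty square, of side $s$ say. Some corner of the square is at distance at least $s/2$ from the line of $e$. Since $\sin20^\circ<1/(2\sqrt2)$, the square contains an isosceles triangle $\Theta$ with base $e$ and base angles $20^\circ$. Let $\iota:\Theta\to X$ be the immersion.

Let $x,x'\in e$, in this order, map to the midpoints of the two chords. They are at least $R/2$ from each other and from $p$ and $p'$. Suppose the chords are less than $R/20$ apart. Comparing with the flat chart on $V$, we get $\iota(\xi+v)=\iota(\xi)$ on a nonempty open subset of $\Theta\cap(\Theta-v)$ near $x$. Here $v=x'-x+\eta$, where $\eta$ is perpendicular to $e$ and $0<|\eta|<R/20$. The identity extends to the whole convex set $\Theta\cap(\Theta-v)$. According to the sign of $\eta$, one of $p+v$ and $p'-v$ lies in the interior of $\Theta$. That point maps to $\Sigma$, although the square is empty.
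\end{proof}

\subsection{Necks}

The next lemma is a form, with additive errors, of Minsky's decomposition into flat and expanding annuli \cite{Mi}. Here $q$ need not be generic.

Fix a large constant $R_0=R_0(S)$. From a collar, delete the circles $\{y={\rm const}\}$ that come within $R_0$, in the coordinate $z$, of a zero of $q$ or of an end of the collar. The boundedly many annuli that remain are the {\em necks}. The {\em degree} $\nu$ of a neck is the winding number of $f$ around it, where $q=f(z)dz^2$.

\begin{lemma}
\label{lem:neck}
Let $U$ be a neck.
\begin{enumerate}
\item If $\nu\neq0$, then $x$ varies by at most $2$ along any flat straight segment in $U$. The flat length of the circle at height $y$ is $\asymp ce^{-\pi\nu y}$, for some $c>0$.
\item If $\nu=0$, then $U$ lies in a cylinder. The flat coordinate $\omega\in{\bf C}/\Z$ of that cylinder can be chosen so that $\omega-z$ is bounded on $U$.
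\item There is $M_1$ such that each cylinder $C$ of modulus at least $M_1$ contains a neck $U_C$ of degree $0$ with $\md(C)-\md(U_C)$ bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:log}, $f'/f$ is bounded on the $(R_0-1)$-neighborhood of $U$. It is periodic with mean $2\pi i\nu$, and its nonconstant Fourier modes decay exponentially away from the boundary of that neighborhood. So if $R_0$ is large, then on the $1$-neighborhood $U^+$ of $U$ we have
\begin{equation}
\label{eq:neck}
f(z)=c_0e^{2\pi i\nu z}(1+\epsilon(z)),\qquad|\epsilon(z)|\leq10^{-2}e^{-\dist(z,\partial U^+)}.
\end{equation}

(1) Along a straight segment $z(u)$, the argument of $f(z)z'(u)^2$ is constant. So $\arg z'=\theta_0-\pi\nu x$, up to an error less than $10^{-2}$. The lines on which $\theta_0-\pi\nu x\in\pi\Z$ are spaced $1/|\nu|$ apart, and can be crossed alternately only to the right and only to the left. This bounds the variation of $x$. The length estimate is immediate from (\ref{eq:neck}).

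(2) Let $\omega$ be a primitive of $\sqrt f$, scaled to have period $1$. The error in (\ref{eq:neck}) is integrable in $y$, so after adding a constant, $\omega-z$ and its derivative are less than $1/10$ on $U^+$. The level sets of $\im\omega$ that meet $U$ are therefore closed geodesics in $U^+$.

(3) Lift $C$ to the annular cover of its core. Then $z=F(\omega)$, where $F$ is univalent on the strip $0<\im\omega<\md(C)$ and $F(\omega+1)=F(\omega)+1$. Koebe's distortion theorem gives $|F''/F'|\leq4/\dist(\omega,\partial C)$. In particular $F'$ has winding number $0$ when $\md(C)$ is large. The argument for (2) now shows that $F(\omega)-\omega$ is within $O(1)$ of a constant, away from a bounded neighborhood of $\partial C$. So $C$ contains a round subannulus of the collar of modulus $\md(C)-O(1)$. After a further bounded trimming, this lies in a neck. That neck has degree $0$, and by (2) it lies in $C$.
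\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:siegel}]
We may assume $\Omega=\Omega(P,L)$. Enlarge $M_1$ so that $M_1\geq M_0$ and the core of any cylinder of modulus at least $M_1$ belongs to $P$. By (\ref{eq:twist}) we may replace $\tau$ by the product over these cylinders only. Support each $T_C$ in $U_C$.

Represent $\beta$ as in Lemma \ref{lem:normal}. There are boundedly many zeros, so we can choose the radial arcs at a definite distance from them. We can also push the arcs in $X_P$ a definite distance away from the zeros, keeping their length bounded. By Lemma \ref{lem:small}, the part of the loop outside the necks then has bounded weight. So does any arc of bounded length on a boundary circle of a neck. It remains to treat boundedly many radial arcs across necks.

Suppose the neck has $\nu\neq0$. A lifted edge that meets the lifted radial arc must leave the lifted neck. By Lemma \ref{lem:neck}(1) it does so within distance $2$ of an endpoint of the arc. So the radial arc has bounded weight.

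Suppose $\nu=0$ and the neck is not one of the $U_C$. By Lemma \ref{lem:neck}(2),(3) it has bounded modulus, and the radial arc again has bounded weight.

Finally suppose the neck is $U_C$. An edge $e$ crossing $C$ has twisting $n_C+O(1)$. By Lemma \ref{lem:strip}, it twists at most $3$ times per unit of modulus. By Lemma \ref{lem:neck}(2),(3), it therefore has a subarc crossing $U_C$ along which $x$ changes by $n_C+O(1)$. The image of the radial arc under $T_C^{n_C}$ is then homotopic to a parallel copy of this subarc, which crosses no edge, together with two arcs of bounded length in $\partial U_C$.

Altogether, $\tau\beta$ has a representative with boundedly many crossings.
\end{proof}

\section{Exact reduction theory}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A $\Gamma$-minimizing segment is also minimizing for every subgroup of $\Gamma$. So we may assume that $\Gamma$ is normal and torsion-free, and hence acts freely.

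\head{Step 1 (Making $q$ generic):}
Let $Y'$ be a point of $[X,Y]$ other than $Y$, or let $Y'=X$ if $X=Y$. We claim that $d(\psi X,Y')>d(X,Y')$ for all $\psi\in\Gamma\setminus\{1\}$. This is clear if $Y'=X$. Otherwise, if it fails, then $d(\psi X,Y')+d(Y',Y)\leq d(X,Y)\leq d(\psi X,Y)$. So $[\psi X,Y']\cup[Y',Y]$ is a geodesic of the same length as $[X,Y]$. Unique extension gives $\psi X=X$, which proves the claim.

By proper discontinuity, $[X,Y'']$ is $\Gamma$-minimizing for all $Y''$ near $Y'$. The set $\phi\Omega$ is open, and $e^{i\theta}q$ is generic for all but countably many $\theta$. So after moving $Y$ slightly we may assume that $[X,Y]=r([0,T])$ with $q$ generic.

\head{Step 2 (Bounding intersections):}
Fix a finite set ${\mathcal B}$ of simple closed curves that fills $S$. For $\beta,\beta'\in{\mathcal B}$, Proposition \ref{prop:siegel} bounds $L_{q_0}(\beta)$ and $L_{q_T}(\phi\beta')$. Proposition \ref{prop:cross} then bounds $L_{q_0}(\phi\beta')$, and (\ref{eq:int}) bounds $i(\beta,\phi\beta')$. Only finitely many curves have bounded intersection with ${\mathcal B}$, and the stabilizer of ${\mathcal B}$ is finite. So $\phi$ lies in a finite set depending only on $\Omega$ and $\Gamma$.
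\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (1) is immediate. For the rest, let $\Omega$ be a Siegel set whose $\Gamma$-translates cover $\Teich(S)$, let $\Phi$ be given by Theorem \ref{thm:main}, and put $\Omega'=\Phi\Omega$.

(2) A minimizing geodesic has a lift that meets $\Omega$, and by the theorem this lift lies in $\Omega'$. Suppose it contains a ray, with vertical foliation $F$. One of the finitely many pants decompositions $P$ defining $\Omega'$ has bounded hyperbolic length, hence bounded extremal length, at arbitrarily large times. Since $\Ext_{r(t)}(\alpha)\geq e^{2t}i(\alpha,F)^2$, we get $i(\alpha,F)=0$ for all $\alpha\in P$. So $F$ is a weighted multicurve supported on $P$. For a line, apply this in both directions.

(3) Lift two given points to $X,Y\in\Omega$. Each minimizing geodesic between them lifts to a segment $[X,\phi Y]$ with $\phi\in\Phi$, which gives the first bound.

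For $X\in\Omega$ we have $\Dir(X)\subset\Omega'$. Theorem \ref{thm:main}, applied to $\Omega'$ and segments of length zero, shows that $\Psi=\{\psi\in\Gamma:\Omega'\cap\psi\Omega'\neq\emptyset\}$ is finite. Let $Y\notin\Dir(X)$, and let $Z$ be the last point of $[X,Y]$ in $\Dir(X)$. By proper discontinuity there are $\psi\in\Gamma$ and points $Z_j\to Z$ of $(Z,Y]$ with $Z_j\in\psi\Dir(X)$ and $d(\psi X,Z_j)<d(X,Z_j)$. Then $Z\in\Dir(X)\cap\psi\Dir(X)$, so $\psi\in\Psi$. The triangle inequality gives $d(\psi X,Y)<d(X,Y)$. So the half-spaces indexed by $\Psi$ already cut out $\Dir(X)$.
\end{proof}

\section{Rays and horofunctions}
\label{sec:rays}

\subsection{The distance formula}

We use two classical results. Kerckhoff's formula \cite[Theorem 4]{Ke} states that $e^{2d(X,Y)}=\sup_F\Ext_Y(F)/\Ext_X(F)$. Strebel's theorem \cite[Theorem 21.7]{St} states that, for each $X$ and each weighted multicurve $\mu\neq0$, there is a Strebel differential $q$ on $X$ with $\mu_q=\lambda\mu$ for some $\lambda>0$. Put
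$$E_X(\mu)=\sup_F\frac{\sum_\gamma\mu(\gamma)\,i(F,\gamma)^2}{\Ext_X(F)}.$$
For the cylinders of $q$, equality holds in (\ref{eq:lower}) when $F$ is the horizontal foliation of $q$. So $E_X(\mu)=1/\lambda$. By (\ref{eq:lower}) again, $\lambda\mu$ is the largest multiple of $\mu$ that is realized by disjoint annuli in $X$. Hence
$$1/\Lambda_X(\mu)=\inf_{\phi\in\Gamma}E_{\phi X}(\mu).$$

\begin{proof}[Proof of Theorem \ref{thm:defect}]
\head{Step 1 (Finitely many markings suffice):}
By Bers' theorem (see \cite[Chapter 5]{Bu}), the curves shorter than $\pi/2$ on any surface extend to a pants decomposition of bounded length. So there are $L>2$ and a finite set ${\mathcal P}$ of pants decompositions, meeting every $\Gamma$-orbit, with the following property. Each point of $\M_\Gamma$ has a lift $Y\in\Omega(P,L)$ with $P\in{\mathcal P}$ and $\mu_Y$ supported on $P$. Lift $K$ to a compact set, and choose a Siegel set containing it and these $\Omega(P,L)$. Let $\Phi$ be as in Corollary \ref{cor:main}(1).

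For $Y\in\Omega(P,L)$, let $\mu_Y^P$ be the part of $\mu_Y$ supported on $P$. Lemma \ref{lem:ext} and Kerckhoff's formula give, for every $Z$,
\begin{equation}
\label{eq:both}
E_Z(\mu_Y^P)\leq e^{2d(Z,Y)}\leq E_Z(\mu_Y^P)+O\big(e^{2d(Z,X_0)}\big).
\end{equation}

Let $\mu$ be supported on $P\in{\mathcal P}$. Define $Y_s\in\Omega(P,L)$ by $\ell_\alpha=\pi/(s\mu(\alpha)+2)$ and $\theta_\alpha=0$, so that $\mu^P_{Y_s}=s\mu$. For $X\in K$ and any fixed $\psi\in\Gamma$,
$$s\min_{\phi\in\Phi}E_{\phi X}(\mu)\leq e^{2d_\Gamma(X,Y_s)}\leq sE_{\psi X}(\mu)+O\big(e^{2d(\psi X,X_0)}\big).$$
Dividing by $s$ and letting $s\to\infty$, we obtain
\begin{equation}
\label{eq:min}
1/\Lambda_X(\mu)=\min_{\phi\in\Phi}E_{\phi X}(\mu).
\end{equation}
Statement (1) follows by taking the minimum of (\ref{eq:both}) over $Z\in\Phi X$.

Equation (\ref{eq:min}) also shows that $1/\Lambda_X(\mu)$ is Lipschitz in $\mu$ on the cone of weights on any pants decomposition. The Lipschitz constant is uniform over $X\in K$ and, by $\Gamma$-invariance, over all pants decompositions.

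\head{Step 2 (Collars along a ray):}
For a curve $\gamma$, let $m_t(\gamma)$ be the modulus of the cylinder of $q_t$ with core $\gamma$, or $0$ if there is none. We claim that
\begin{equation}
\label{eq:collar}
\mu_{r(t)}(\gamma)=m_t(\gamma)+O(1+t),
\end{equation}
with a constant depending on $q$ but not on $\gamma$.

The lower bound holds because $m_t(\gamma)\leq\pi/\ell_\gamma$. For the upper bound, the necks of degree $0$ are disjoint and lie in the cylinder, so their total modulus is at most $m_t(\gamma)$. In a neck of nonzero degree, each circle has flat length $\gtrsim e^{-t}$, because essential curves have $q_0$-length bounded below. It has flat length $\lesssim1$ by (\ref{eq:neck}), because the total area is $1$. By Lemma \ref{lem:neck}(1), such a neck has modulus $O(1+t)$. The rest of the collar has bounded modulus, and (\ref{eq:collar}) follows.

If a cylinder of $q_0$ has area $a$, and its core has width $w$ and height $h$, then
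$$e^{-2t}m_t(\gamma)=\frac{a}{h^2+e^{4t}w^2}.$$
This is constant for vertical cylinders and tends to $0$ for the others. Only finitely many cylinders have $h^2+w^2$ below a given bound, so the convergence is uniform. Therefore
\begin{equation}
\label{eq:conv}
\sup_\gamma\big|e^{-2t}\mu_{r(t)}(\gamma)-\mu_q(\gamma)\big|\to0 .
\end{equation}

\head{Step 3 (The limit):}
For large $t$, the support of $\mu_{r(t)}$ contains that of $\mu_q$. Statement (1), the Lipschitz property and (\ref{eq:conv}) give $e^{2d_\Gamma(X,r(t))-2t}\to1/\Lambda_X(\mu_q)$, which is the formula in (2). The function $t-d_\Gamma(r(0),r(t))$ is nonnegative and nondecreasing, so it vanishes identically exactly when its limit is $0$.
\end{proof}

\head{Recovering the Farb-Masur theorem.}
The limit in Theorem \ref{thm:defect}(2) is finite exactly when $\mu_q\neq0$, which is the ADM statement. EDM rays are Strebel by Corollary \ref{cor:main}(2).

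Conversely, let $q$ be Strebel, and let $\phi\in\Gamma$ realize $\Lambda_{r(t)}(\mu_{q_t})\geq1$. Then $\pi/\ell_{\phi\gamma}(r(t))\geq e^{2t}\mu_q(\gamma)$ for all $\gamma$. For large $t$, (\ref{eq:conv}) forces $\mu_q(\phi\gamma)\geq\mu_q(\gamma)$ for all $\gamma$, and so $\phi\mu_q=\mu_q$. Hence $\Lambda_{r(t)}(\mu_{q_t})=1/E_{r(t)}(\mu_{q_t})=1$, and the ray minimizes from time $t$ on.

\subsection{The horofunction boundary}

\begin{proof}[Proof of Theorem \ref{thm:horo}]
The space $\CC(S)/\Gamma$ is compact. By (\ref{eq:min}), the map $[\mu]\mapsto h_\mu$ is continuous on it. Write $|\mu|$ for the total weight of $\mu$.

If $Y_j$ leaves every compact set, then $|\mu_{Y_j}|\to\infty$ by Mumford's compactness criterion. If also $[\mu_{Y_j}]\to[\mu]$, and we normalize so that $|\mu|=1$, then Theorem \ref{thm:defect}(1) gives
$$e^{2d_\Gamma(X,Y_j)}/|\mu_{Y_j}|\to1/\Lambda_X(\mu)$$
locally uniformly in $X$. So $Y_j\to h_\mu$. By compactness, every boundary point has this form.

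Given $X$ and $\mu$, choose $\phi$ realizing $\Lambda_X(\mu)$, and let $q$ be the Strebel differential on $X$ with $\mu_q$ proportional to $\phi\mu$. Then $\Lambda_X(\mu_q)=1$. By Theorem \ref{thm:defect}(2), the ray of $q$ is minimizing and converges to $h_\mu$. In particular each $h_\mu$ is a boundary point.

It remains to prove injectivity. Suppose $h_\mu=h_{\mu'}$. After scaling $\mu'$, we have $\Lambda_X(\mu)=\Lambda_X(\mu')$ for all $X$. Take $X=Y_s$, the surface built from $\mu$ in Step 1 above. Its collars show that $\Lambda_{Y_s}(\mu')=\Lambda_{Y_s}(\mu)\geq s$. So there is $\phi_s\in\Gamma$ with
$$\pi/\ell_{\phi_s\gamma}(Y_s)\geq s\mu'(\gamma)\qquad\mbox{for all }\gamma .$$
On $Y_s$ we have $\pi/\ell_\alpha=s\mu(\alpha)+O(1)$, uniformly over all curves $\alpha$. Since $\mu$ and $\mu'$ take finitely many values, it follows that $\phi_s\mu'\leq\mu$ coefficientwise for large $s$. By symmetry, some $\Gamma$-translate of $\mu$ is at most $\mu'$. Thus $|\mu|=|\mu'|$, and so $\phi_s\mu'=\mu$.

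A continuous bijection from a compact space to a Hausdorff space is a homeomorphism. The converse direction of the convergence criterion follows by passing to subsequences.
\end{proof}

\end{document}
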